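\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pro}{\mathbf P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title[Coupled KPZ limit with arbitrary coupling]{Coupled KPZ equation limit of exclusion processes with an arbitrary coupling tensor}
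\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak universality for systems of Kardar--Parisi--Zhang (KPZ) equations on the circle, with arbitrary viscosities and an arbitrary coupling tensor. Multi-lane exclusion processes with any even, reflection symmetric, local drift of critical strength converge to such a system, and every tensor arises in this way. The convergence holds for the centered height, from deterministic initial conditions, up to the explosion time of the limit. We do not assume the trilinear condition, and we use neither a Hopf--Cole transform nor an invariant measure.
\end{abstract}

\maketitle

\section{Introduction}

This paper derives the general system of coupled KPZ equations from interacting particle systems. The system is
\begin{equation}\label{eq:KPZ}
\partial_t h^a=\nu_a\partial_x^2h^a+\sum_{b,c=1}^d\Gamma^a_{bc}\,\partial_xh^b\,\partial_xh^c+\sqrt{2\nu_a}\,\xi^a,\qquad a=1,\dots,d,\quad x\in\T:=\R/\Z,
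\end{equation}
where $\nu_a>0$, $\Gamma^a_{bc}=\Gamma^a_{cb}$, and the $\xi^a$ are independent space-time white noises. The strength of each noise can be changed by rescaling $h^a$. For $d=1$ this is the KPZ equation \cite{KPZ}. For $d\ge2$ it describes drifting lines \cite{EK}, and its spatial derivative is the basic equation of nonlinear fluctuating hydrodynamics \cite{FSS,Sp} for modes that share a characteristic velocity. Local solutions are constructed in \cite{FH,KM} and by the theory of regularity structures \cite{H14}.

The rescaling $h\mapsto N^{-1/2}h(N^2t,Nx)$ preserves the linear terms of \eqref{eq:KPZ} and multiplies $\Gamma$ by $N^{1/2}$. One therefore expects \eqref{eq:KPZ} to govern, at length $N$ and time $N^2$, particle systems whose asymmetry is of order $N^{-1/2}$. This is \emph{weak universality}.

Derivations from particle systems have mostly relied on one of two special structures. The first is a microscopic Hopf--Cole transform. It was used by Bertini and Giacomin \cite{BG} for the simple exclusion process, by Corwin and Tsai \cite{CT} for the higher-spin exclusion processes, and in \cite{CGST,DT,Lin} for other models. Yang \cite{Y} extended this approach to a general local drift without explicit invariant measures, when that drift has relative size $N^{-1}$. The second structure is an explicit invariant measure, which leads to the energy solutions of \cite{GJ,GP}. It was pointed out in \cite{CT} that Hairer's solution theory had not yet produced a weak universality result. It has since done so for continuum models \cite{HQ} and for the simple exclusion process \cite{HMW}.

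For $d\ge2$ these two structures are in general unavailable \emph{even for the limit}. A Hopf--Cole transform is known only for special tensors. White noise is formally invariant for $\partial_xh$ only under the \emph{trilinear condition} that $\Gamma^a_{bc}$ is symmetric in all three indices. Without it no formula for an invariant measure is known in general, the equation typically needs a logarithmic renormalization, and the general theory gives only local solutions \cite{FH,KM}. The existing derivations of coupled equations \cite{ABGS,BFS,BM,Hay} concern stationary dynamics, and their limits preserve white noise. The non-trilinear equations have been studied numerically, see \cite{RDKS}, but to our knowledge they have not been derived from a particle system.

We consider $d$ exclusion processes on a ring of $N$ sites, coupled through a drift of size $N^{-1/2}$. The drift may be any local function of all the lanes that is even and reflection symmetric. This is a lattice counterpart of the even nonlinearities of \cite{HQ}. Theorem~\ref{thm:main} states that the centered height converges to the solution of \eqref{eq:KPZ}, with $\Gamma$ equal to half the Hessian of the mean current. Corollary~\ref{cor:all} states that all $\Gamma$ occur.

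The proof has three steps. First we bound the correlation functions of all orders up to times $N^{2-\theta}$, for any $\theta>0$. Here we follow the idea of the $v$-functions of \cite{DP}, which is to control the hierarchy of correlations for a short time and then restart. The new ingredient is a weight, built from pairs of points attached to a third point, that is stable under the hierarchy at the critical asymmetry. Second, we show that over a time $N^{2-\theta}$ the perturbation series of the particle system and of the mollified equation agree to any fixed order. Third, we pass to macroscopic times by a Lindeberg replacement. Regularity structures enter only through the local theory of the continuum equation.

\subsubsection*{Outline}
Section~\ref{sect:main} defines the model, states the results, and reduces them to three propositions. Section~\ref{sect:hier} sets up the hierarchy and proves the weighted estimate. Sections~\ref{sect:mom}, \ref{sect:comp} and~\ref{sect:lind} carry out the three steps above.

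\section{Definition of the Model and Results}\label{sect:main}

Fix $d\ge1$ and $\nu_1,\dots,\nu_d>0$. Let $N$ be a large even integer and set $\e:=N^{-1/2}$. A site $i=(a,x)$ consists of a \emph{lane} $a\in\{1,\dots,d\}$ and a position $x\in\Z/N\Z$. Distances between sites refer to their positions only. A configuration assigns a spin $\sigma_i=\sigma^a_x\in\{\pm1\}$ to each site, with $\sum_x\sigma^a_x=0$ for every $a$. The bond $e=(a,x)$ joins $e^-:=(a,x)$ to $e^+:=(a,x+1)$ and has position $x+\frac12$. We write $\sigma^e$ for $\sigma$ with these two spins exchanged.

Fix real functions $F_1,\dots,F_d$, each depending on finitely many of the spins $(\sigma^b_y)_{b\le d,\,y\in\Z}$, such that
\begin{equation}\label{eq:sym}
F_a(-\sigma)=F_a(\sigma),\qquad F_a(\check\sigma)=F_a(\sigma),\quad\text{where }\check\sigma^b_y:=\sigma^b_{1-y}.
\end{equation}
For $e=(a,x)$ let $F_e(\sigma):=F_a(\sigma_{x+\cdot})$.

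\begin{definition}
The process $\sigma(t)$ is the Markov chain with generator $\cS+\e A$, where
\[
\cS f:=\sum_{e=(a,x)}\nu_a\big(f(\sigma^e)-f(\sigma)\big),\qquad
Af:=\sum_e\tfrac12(\sigma_{e^+}-\sigma_{e^-})F_e(\sigma)\big(f(\sigma^e)-f(\sigma)\big).
\]
Let $h_\sigma:\T\to\R^d$ be the piecewise linear function of mean zero with $h^a_\sigma(\frac xN)-h^a_\sigma(\frac{x-1}N)=\e\sigma^a_x$. The scaled height is $h^N_t:=h_{\sigma(N^2t)}$.
\end{definition}

In words, a corner of the $a$-th interface flips up at rate $\nu_a+\e F_e$ and down at rate $\nu_a-\e F_e$. Let $\Ex_m$ denote expectation under the product measure with mean $m_b$ in lane $b$. For $e$ in lane $a$ set
\begin{equation}\label{eq:Gamma}
j_e:=(1-\sigma_{e^-}\sigma_{e^+})F_e,\qquad \bar\jmath_a:=\Ex_0\,j_e,\qquad
\Gamma^a_{bc}:=\tfrac12\,\partial_{m_b}\partial_{m_c}\Ex_m\,j_e\big|_{m=0}.
\end{equation}

We next recall the meaning of \eqref{eq:KPZ}. Let $\cC^\alpha$ be the closure of the smooth mean zero functions $\T\to\R^d$ under
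\[
\|h\|_\alpha:=\max_a\sup_{x\ne y}|h^a(x)-h^a(y)|/|x-y|^\alpha .
\]
Throughout we fix $\frac13<\alpha<\alpha'<\frac12$ and $T>0$, and $\Delta$ acts as $\nu_a\partial_x^2$ in lane $a$. Fix an even $\varrho\in C_c^\infty(\R)$ of integral one. Let $\Phi^z_{s,t}$ be the flow of \eqref{eq:KPZ} with $\Gamma$ replaced by $z\Gamma$, with the noise convolved in space with $N\varrho(N\cdot)$, and with the spatial mean subtracted. Write $\Phi:=\Phi^1$.

\begin{proposition}[Local theory]\label{prop:local}
There are $c,C>0$ and functions $M_N\ge2$ of $\xi$, with $\sup_N\Ex M_N^k<\infty$ for all $k$, such that the following holds almost surely. For all $s\in[0,T]$, all complex $z$, all complex valued $f\in\cC^\alpha$ and all $t\le(M_N+|z|+\|f\|_\alpha)^{-C}$, the solution $\Phi^z_{s,s+t}f$ exists, is holomorphic in $(z,f)$, and satisfies
\begin{equation}\label{eq:local}
\|\Phi^z_{s,s+t}f-e^{t\Delta}f\|_{\alpha'}\le t^c .
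\end{equation}
Further, for each $h_0\in\cC^\alpha$ there is a continuous $\cC^\alpha$-valued process $(h_t)_{t<T_*}$, defined up to its explosion time $T_*\in(0,\infty]$, with the following property. If $f_N\to h_0$ in $\cC^\alpha$, then on $\{T<T_*\}$ we have $\Phi_{0,\cdot}f_N\to h$ in $C([0,T],\cC^\alpha)$, in probability.
\end{proposition}

\begin{proof}
This is the standard theory, and we only explain how to extract the above form. For equal viscosities see also \cite[Theorem~1.1 and Section~2]{FH}. Let $M_N$ be $2$ plus the norm of the BPHZ model of the mollified noise on $[-1,T+2]\times\T$. These models have uniformly bounded moments and converge \cite{CH,HS}. The counterterms \cite{BCCH} are constants, since the one linear in $\partial_xh$ vanishes by the symmetry $x\mapsto-x$. They disappear when the mean is subtracted. The solution is therefore the reconstruction of the fixed point of
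\[
H=\mathcal P\,\ind_{(s,\infty)}\big(z\Gamma(\partial H,\partial H)+\sqrt{2\nu}\,\Xi\big)+e^{(\cdot-s)\Delta}f
\]
in $\mathcal D^{\gamma,\alpha}$, with $\gamma$ slightly above $\frac32$. The last assertion is the continuity of the solution map \cite[Section~7.3]{H14}. The bounds of \cite[Sections~6--7]{H14} on products and on $\mathcal P$ are polynomial in the norm of the model and gain a positive power of $t$. Hence the Picard iterates, which are polynomials in $(z,f)$, converge uniformly in the stated range of $t$. The quadratic term has weight $2\alpha-2$ at time $s$. Both this number and the homogeneity of $\Xi$ exceed $\alpha'-2$, so the first term on the right has norm at most $t^c$ in $\mathcal D^{\gamma,\alpha'}$. This gives \eqref{eq:local}.
\end{proof}

We call $h$ the (centered) solution of \eqref{eq:KPZ}. Its derivative solves the corresponding system of stochastic Burgers equations. Our main result is the following.

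\begin{theorem}\label{thm:main}
Assume \eqref{eq:sym}. Suppose that the initial conditions are deterministic and that $h^N_0\to h_0$ in $\cC^\alpha$ for some $\alpha\in(\frac13,\frac12)$. Let $h$ be the solution of \eqref{eq:KPZ} started from $h_0$, with $\Gamma$ as in \eqref{eq:Gamma}. Then for every $T>0$ there are couplings of $h^N$ and $h$ such that
\[
\ind_{\{T<T_*\}}\,\sup_{t\le T}\|h^N_t-h_t\|_\infty\longrightarrow0\quad\text{in probability, as }N\to\infty .
\]
In particular, if $T_*=\infty$ almost surely, then $h^N$ converges in law to $h$, locally uniformly in time.
\end{theorem}

\begin{corollary}\label{cor:all}
For every $d$, every $\nu_1,\dots,\nu_d>0$ and every tensor with $\Gamma^a_{bc}=\Gamma^a_{cb}$, the system \eqref{eq:KPZ} is the limit of an exclusion process in the sense of Theorem~\ref{thm:main}.
\end{corollary}

\begin{proof}
Take $F_a=\sum_{b,c}\Gamma^a_{bc}\sigma^b_{-1}\sigma^c_2$. This satisfies \eqref{eq:sym}, and $\Ex_m\,j_e=(1-m_a^2)\sum_{b,c}\Gamma^a_{bc}m_bm_c$.
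\end{proof}

\begin{remark}
(a) By Skorokhod representation, the theorem extends to random initial conditions that converge in law in $\cC^\alpha$, such as the uniform measure.

(b) For $d=1$ we have $T_*=\infty$, and $h$ is the centered Hopf--Cole solution. The theorem then covers general drifts satisfying \eqref{eq:sym} at the critical strength, which is the regime left open in \cite{Y} where the drift changes the quadratic coefficient.

(c) Both symmetries in \eqref{eq:sym} are used in the proof. We do not treat drifts without them, nor the spatial mean of the height, nor the infinite line.
\end{remark}

We use the following conventions. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We write $X\lesssim Y$ if $|X|\le CY$. We write $X\prec Y$ if, for every $\delta>0$, we have $|X|\le N^\delta Y$ up to a negligible error. All bounds are uniform over positions, times and admissible initial conditions, and hold for $N$ large.

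Let $p^N_t$ be the lattice version of $e^{t\Delta}$ with mesh $1/N$, acting on piecewise linear functions. Given $\theta\in(0,1)$, let $\tau$ be the number of the form $T2^{-j}$ in $(\frac14N^{-\theta},\frac12N^{-\theta}]$. The next three propositions are proved in Sections~\ref{sect:mom}, \ref{sect:comp} and~\ref{sect:lind}.

\begin{proposition}\label{prop:reg}
There is $c_0=c_0(\alpha)>0$ with the following property. For all $\theta\in(0,1)$ and $R<\infty$, if $\|h_0^N\|_\alpha\le R$, then w.o.p.
\[
\sup_{t\le2\tau}\|h^N_t-p^N_th^N_0\|_\alpha\le N^{-c_0\theta},\qquad\|h^N_{2\tau}\|_{1/2}\le\tau^{-1}.
\]
\end{proposition}

\begin{proposition}\label{prop:step}
There are an integer $n_0$ and $\theta\in(0,1)$ with the following property. Let $\|h^N_0\|_\alpha\le R$. Let $\varphi:\cC^\alpha\to[0,1]$ be measurable, with Fr\'echet derivatives up to order $n_0$ bounded by $\Lambda\ge1$ on $\{\|f\|_\alpha<R+1\}$. Then
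\[
\big|\Ex\varphi(h^N_{2\tau})-\Ex\varphi(\Phi_{0,\tau}h^N_\tau)\big|\lesssim\Lambda\tau^2 .
\]
Here $\xi$ is independent of the particle system, and $\varphi:=0$ after an explosion.
\end{proposition}

For each $N$ and $1\le k\le T/\tau$, let $\cL_k$ be a family of at most $N^C$ affine functionals on $\cC^\alpha$ whose linear parts have norm at most one. Fix $R>\sup_N\|h^N_0\|_\alpha$. We say that a path $f$ is \emph{$\delta$-admissible} if $\|f_{k\tau}\|_\alpha\le R+\delta$ and $l(f_{k\tau})\le\delta$ for all such $k$ and all $l\in\cL_k$.

\begin{proposition}\label{prop:tube}
In the setting of Theorem~\ref{thm:main}, with $\theta$ as in Proposition~\ref{prop:step}, for every $\delta\in(0,\frac13)$,
\[
\Pro(h^N\text{ is $3\delta$-admissible})\ge\Pro(T<T_*,\ h\text{ is $0$-admissible})-o(1).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\delta>0$. By the continuity of $h$ we can choose $R$, a finite set $D\subset(0,T]\times\T$ whose times are dyadic multiples of $T$, and finitely many disjoint closed cubes $Q_i\subset\R^{d|D|}$ of side at most $\delta$, such that the events
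\[
O_i:=\Big\{T<T_*,\ \sup_{t\le T}\|h_t\|_\alpha\le R,\ h|_D\in Q_i,\ \sup_{[0,T]\times\T}|h-g_i|\le2\delta\Big\}
\]
cover $\{T<T_*\}$ up to probability $\delta$. Here $g_i(t,x)$ is the value of the center of $Q_i$ at a point of $D$ nearest to $(t,x)$.

Apply Proposition~\ref{prop:tube} to the constraints that $f|_D\in Q_i$ and that $|f-g_i|\le2\delta$ on the grid $\{(k\tau,x/N)\}$. Take the slack smaller than $\delta$ and than half the distance between any two cubes. This gives disjoint events $O^N_i$ for the particle system with $\Pro(O_i^N)\ge\Pro(O_i)-o(1)$. We may thus couple $h^N$ and $h$ so that $\Pro(O_i\setminus O^N_i)\to0$ for all $i$. On $O_i\cap O^N_i$ the two paths differ by at most $5\delta$ on the grid. By Proposition~\ref{prop:reg} they then differ by at most $5\delta+o(1)$ everywhere, with probability tending to one. Now let $\delta\to0$ slowly with $N$.
\end{proof}

\section{The Hierarchy of Correlations}\label{sect:hier}

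We treat two models in parallel. In the \emph{particle model}, the monomials are $\sigma_S:=\prod_{i\in S}\sigma_i$, where $S$ is a tuple of distinct sites.

The \emph{Gaussian model} is the mollified equation in microscopic units. If $f$ evolves by $\Phi$, then $u(t,x):=\e(\partial_xf)(t/N^2,x/N)$ solves
\[
\partial_tu=\Delta u+\e\,\partial_x\Gamma(u,u)+\sqrt{2\nu}\,\partial_x(\varrho*\xi),\qquad x\in\R/N\Z,
\]
for another white noise $\xi$. In this model sites and bonds are both points of $\{1,\dots,d\}\times\R/N\Z$, and sums over them mean integrals. The monomial $\sigma_S$ is the Wick product ${:}\prod_{i\in S}u(i){:}$ for the covariance $\delta_{ab}\,\varrho*\varrho(x-y)$. We again write the generator as $\cS+\e A$, where $A$ comes from the nonlinearity. By It\^o's formula, $\cS\sigma_S$ is obtained by applying $\Delta$ to each point of $S$.

A \emph{correlation function} is any symmetric function $v(S)$ of tuples. It defines a linear functional on polynomials by $v[\sigma_S]:=v(S)$, and operators act on it by $(Av)(S):=v[A\sigma_S]$. For particles, $v_t(S):=\Ex\sigma_S(t)$ solves $\partial_tv=\cS v+\e Av$. The semigroup $P_t:=e^{t\cS}$ preserves the degree $n=|S|$. It is the semigroup of $n$ symmetric exclusion particles, or of $n$ Brownian motions.

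For a symmetric function $g$ of $n$ points, summation by parts gives
\begin{equation}\label{eq:sbp}
\sum_Sg(S)A\sigma_S=-n\sum_{e}\sum_{|U|=n-1}D_eg(U)\,J_{e,U}.
\end{equation}
In the Gaussian model, $D_eg(U):=\partial_1g(e,U)$ and $J_{e,U}:={:}\Gamma^a(u,u)(x){:}\,\sigma_U$ for $e=(a,x)$. In the particle model,
\begin{equation}\label{eq:J}
D_eg(U):=g(e^+,U)-g(e^-,U),\qquad J_{e,U}:=\big(\ind_{\{e\cap U=\emptyset\}}\,j_e-\bar\jmath_a\big)\sigma_U .
\end{equation}
Here $g(i,U)$ may be defined arbitrarily for $i\in U$. We were free to subtract $\bar\jmath_a$ because $D_eg(U)$ sums to zero along each lane.

The \emph{window} of $e$ is the set of sites, in all lanes, within a large constant distance of $e$. In both models $J_{e,U}$ is a combination of boundedly many monomials $\sigma_{U'}$ with bounded coefficients. Each $U'$ agrees with $U$ outside the window and has $|U'|\le|U|+m_0$, for a constant $m_0$. If the window contains $p-1$ points of $U$ and $q$ points of $U'$, then
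\begin{equation}\label{eq:pq}
p+q\text{ is odd},\qquad(p,q)\ne(1,0).
\end{equation}
The first property holds because $j_e$ is even, and the second because its constant term was removed.

\begin{lemma}\label{lem:kernel}
Let $1\le t\le N^2$ and $|S|=n$, and let $g$ be the symmetric kernel $P_t(S,\cdot)$. For $i,i'$ in the same lane,
\[
g\lesssim t^{-n/2},\qquad|g(i,U)-g(i',U)|\lesssim|i-i'|\,t^{-(n+1)/2}.
\]
\end{lemma}

\begin{proof}
Only the particle model needs proof. Symmetric exclusion from a deterministic state is strongly Rayleigh, and so negatively associated \cite[Proposition~5.1 and Section~4]{BBL}. Each site is occupied with probability $O(nt^{-1/2})$, which gives the first bound.

For the second bound use the symmetry of $P_t$, and run $(i,U)$ and $(i',U)$ with the same stirring. Let each bond of lane $a$ ring at rate $2\nu_a$ and exchange its contents with probability $\frac12$. Once a bond joining the particles from $i$ and $i'$ has rung, these two particles are exchangeable and their contributions cancel. That moment is the exit time from $(0,N)$ of a simple random walk started at $|i-i'|$. It exceeds $t/2$ with probability $O(|i-i'|t^{-1/2})$. On this event apply the first bound over the remaining time $t/2$.
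\end{proof}

We now define the weight. A \emph{diagram} on $S$ is a partition of $S$ into singletons, called \emph{roots}, and pairs, together with a choice of a root $z$ for each pair $\{x,y\}$. Several pairs may choose the same root. For $\lambda\in[\e,1]$ set $W_\lambda(\emptyset):=1$ and
\[
W_\lambda(S):=\sum_{\text{diagrams}}\lambda^{\#\text{roots}}\prod_{\text{pairs}}\frac1{1+|x-z|+|y-z|},\qquad
\|v\|_{\lambda,n}:=\sup_{|S|\le n}\frac{|v(S)|}{W_\lambda(S)} .
\]
Summing first over the pairs, we find for an arc $I$ of length $r\ge1$ that
\begin{equation}\label{eq:mass}
\sum_{S\subset I,\,|S|=n}W_\lambda(S)\lesssim(r\lambda+\sqrt r)^n .
\end{equation}
Let $W^J_\lambda(e,U):=\sum_{U'}W_\lambda(U')$, where the sum is over the monomials of $J_{e,U}$.

\begin{lemma}\label{lem:weight}
Let $1\le\rho\le N$ and $S=(s_1,\dots,s_n)$. Let $B$ be the set of tuples whose $i$-th point is within distance $\rho$ of $s_i$ for each $i$. Then
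\[
\rho^{-n}\sum_{S'\in B}W_\lambda(S')\lesssim W_\lambda(S),\qquad
\rho^{-n}\sum_{(e,U)\in B}W^J_\lambda(e,U)\prec\Big(\lambda+\frac1{\lambda\rho}\Big)W_\lambda(S).
\]
\end{lemma}

\begin{proof}
We regard each factor $\rho^{-1}\sum$ as an average over one point $x$, and write $s_x$ for the corresponding point of $S$. For a pair $\{x,y\}$ with root $z$, the average over $x$ and $y$ of its weight is at most
\begin{equation}\label{eq:pairavg}
C/(\rho+|s_x-s_z|+|s_y-s_z|),
\end{equation}
uniformly in $z$. This proves the first bound.

For the second bound, fix the pattern of $U$ and $U'$ inside the window and a diagram on $U'$. There are boundedly many choices. Call a point outside the window an \emph{orphan} if it is paired with a point inside. Let $o$ be the number of orphans, let $w$ be the number of roots inside the window, and set $k:=p+o$. Since $q\equiv w+o\pmod 2$, \eqref{eq:pq} shows that $k+w$ is odd. We average as follows.
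\begin{itemize}
\item A pair outside the window gives \eqref{eq:pairavg}, with $s_z:=s_1$ if its root is inside.
\item An orphan $y$ belongs to a pair of weight $\lesssim1/(1+|y-e|)$. Its average is $\prec1/(\rho+|s_y-s_1|)$.
\item Each of the $p-1$ points $y$ of $U$ in the window has $O(1)$ possible positions, and has none unless $|s_y-s_1|\lesssim\rho$. It also gives a factor $\lesssim1/(\rho+|s_y-s_1|)$.
\item A pair inside the window has weight at most one. If $k=1$ and $w=0$, such a pair exists by \eqref{eq:pq}, and its root $z$ is outside. In this case the average of $1/(1+|e-z|)$ over $e$ gives an extra factor $\prec\rho^{-1}$.
\end{itemize}
Now build a diagram on $S$. Keep the roots and pairs outside the window, and make $s_1$ a root. Use $s_1$ as the root of the outside pairs whose root was inside. There remain the $k-1$ points from the second and third items. If $k$ is even, make one of them a root. Pair the others arbitrarily, with root $s_1$. For each new pair,
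\[
\frac1{(\rho+|s_x-s_1|)(\rho+|s_y-s_1|)}\lesssim\frac{\rho^{-1}}{1+|s_x-s_1|+|s_y-s_1|}.
\]
Apart from the extra factor, the ratio of our bound to the weight of the new diagram is therefore $\prec\lambda^{w-1}\rho^{-(k-1)/2}$ for odd $k$, and $\prec\lambda^{w-2}\rho^{-k/2}$ for even $k$. If $k$ is even then $w\ge1$, so the ratio is $\prec1/(\lambda\rho)$. The same holds for odd $k\ge3$. If $k=1$, then either $w\ge2$ and the ratio is $\prec\lambda$, or $w=0$ and the extra factor makes it $\prec1/(\lambda\rho)$.
\end{proof}

Define
\[
K_t:=(t+\sqrt t)\,\e P_tA,\qquad\text{and note that}\qquad\int_0^{N^2}\frac{dt}{t+\sqrt t}\prec1 .
\]

\begin{proposition}\label{prop:K}
In both models, for $0<t\le N^2$ and $\lambda\in[\e,1]$,
\[
\|P_tv\|_{\lambda,n}\prec\|v\|_{\lambda,n},\qquad
\|K_tv\|_{\lambda,n}\prec\big(\e\lambda\sqrt{1+t}+\e/\lambda\big)\|v\|_{\lambda,n+m_0}.
\]
\end{proposition}

\begin{proof}
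Let $g=P_t(S,\cdot)$. For particles, define $g(i,U)$ at $i\in U$ by linear interpolation in $i$. Up to a negligible error, $g$ and $Dg$ are supported within distance $\rho:=N\wedge(\sqrt{1+t}\,\log^2N)$ of a permutation of $S$. For $t\ge1$, Lemma~\ref{lem:kernel} gives $g+\sqrt t\,|Dg|\prec\rho^{-n}$, and the claim follows from \eqref{eq:sbp} and Lemma~\ref{lem:weight}. For $t<1$, the function $g+\sqrt t\,|Dg|$ has bounded mass on each unit cell. The same argument applies with a slightly larger window, because $W_\lambda$ varies by a bounded factor on a unit cell.
\end{proof}

\section{Moment Estimates: Proof of Proposition~\ref{prop:reg}}\label{sect:mom}

This section concerns the particle model. Fix $\theta\in(0,1)$, and set
\[
c_0:=\tfrac1{10}\min\{3\alpha-1,\,1-2\alpha\},\qquad H(r):=N^{1/2-\alpha}r^\alpha,\qquad\lambda_t:=1\wedge\frac{H(\sqrt{1+t})}{\sqrt{1+t}} .
\]
Call $\sigma$ \emph{$R$-good} if $\|h_\sigma\|_\alpha\le R$. Equivalently, the sum of the spins over any arc of length $r\le N/2$ in one lane is at most $RH(r)$ in absolute value. Let $p_t$ be the kernel of $P_t$ in degree one. For good $\sigma$, summation by parts gives
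\begin{equation}\label{eq:mean}
|p_t*\sigma|\lesssim\lambda_t,\qquad t\le N^2 .
\end{equation}
We prove the following statement for $\beta=2-\theta$, by induction on $\beta$.
\begin{itemize}
\item[$(C_\beta)$] For all $R$ and $n$, we have $\|v_t\|_{\lambda_t,n}\prec1$, uniformly over $t\le N^\beta$ and $R$-good $\sigma(0)$.
\end{itemize}
We begin with the symmetric dynamics.

\begin{lemma}\label{lem:ssep}
If $\sigma$ is $R$-good and $t\le N^2$, then $(e^{t\cS}\sigma_S)(\sigma)\prec\lambda_t^{|S|}$.
\end{lemma}

\begin{proof}
The lanes are independent under $\cS$, so we may assume that $S$ lies in one lane $a$. Let $m_t:=p_t*\sigma$. The covariance $C_t(x,y)$ of two distinct spins satisfies $C_0=0$ and
\[
\partial_tC=\cS C-\nu_a\ind_{\{|x-y|=1\}}\big(m_t(x)-m_t(y)\big)^2 .
\]
We have $|\nabla m_s|\lesssim(1+s)^{-1/2}$. By Lemma~\ref{lem:kernel}, two particles are adjacent at time $s$ with probability $\prec(1+s)^{-1/2}$. Hence $C_t\prec(1+t)^{-1/2}\lesssim\lambda_t^2$.

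By the strong Rayleigh property \cite{BBL}, the generating function of the number of plus spins in $S$ has only real zeros. After the substitution $(z+1)/(z-1)$, the same holds for the monic polynomial $\Ex\prod_{i\in S}(z+\sigma_i(t))$. By Newton's identity, the sum of the squares of its zeros is
\[
\sum_{i\in S}m_t(i)^2-\sum_{i\ne i'\in S}C_t(i,i')\prec\lambda_t^2 .
\]
Thus each zero is $\prec\lambda_t$. Their product is $\pm\Ex\sigma_S(t)$.
\end{proof}

The next lemma shows that goodness lasts somewhat longer than the range of $(C_\beta)$.

\begin{lemma}\label{lem:good}
Assume $(C_\beta)$. Let $0<\kappa<c_0\theta$ with $\beta+\kappa\le2-\theta$. If $\sigma(0)$ is $R$-good, then w.o.p.\ $\|h^N_t-p^N_th^N_0\|_\alpha\le N^{-c_0\theta}$ for all $t\le N^{\beta+\kappa-2}$. In particular, $\sigma$ remains $(R+1)$-good up to time $N^{\beta+\kappa}$.
\end{lemma}

\begin{proof}
Fix an arc $I$ of length $r\le N/2$ in a lane $a$, and an integer $t\le N^{\beta+\kappa}+1$. Set $\phi_s:=p_{t-s}*\ind_I$ and $Y_s:=\sum_x\phi_s(x)\sigma^a_x(s)$. Then
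\[
dY_s=-\e\sum_x\nabla\phi_s(x)\,(j_{(a,x)}-\bar\jmath_a)\,ds+d\mathcal M_s,
\]
where $\mathcal M$ is a martingale with $d\langle \mathcal M\rangle_s\lesssim\|\nabla\phi_s\|_2^2\,ds$.

Let $s_0\le s_1\le t$ with $\ell:=s_1-s_0\le N^\beta$. Condition on $\sigma(s_0)$, which we assume to be $(R+1)$-good. Set $\rho:=\sqrt{1+\ell}$ and $\mu_s:=1\wedge(r/\sqrt{1+\ell-s})$. At time $s_0+s$ we have $\|\phi\|_1=r$ and $\|\phi\|_\infty+\|\nabla\phi\|_1\lesssim\mu_s$. All monomials of $j_e-\bar\jmath_a$ have even and positive degree. So at this time $(C_\beta)$ gives
\[
\Ex(j_e-\bar\jmath_a)\prec\lambda_s^2,\qquad\Ex\,\sigma_i(j_e-\bar\jmath_a)\prec\lambda_s^3+\frac{\lambda_s}{1+|i-e|}.
\]
Also $|Y_{s_0}|\lesssim r\lambda_{t-s_0}\le r\lambda_s$ by \eqref{eq:mean}, and $\int_{s_0}^{s_1}\|\nabla\phi_s\|_2^2\,ds\lesssim r\wedge\rho$. Consequently,
\begin{align*}
\Ex(Y_{s_1}-Y_{s_0})^2&\prec r\wedge\rho+\e\int_0^\ell\mu_s\big(r\lambda_s^3+\mu_s\lambda_s\big)\,ds\\
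&\prec r\wedge\rho+\e\Big(1\wedge\frac r\rho\Big)\frac r\rho\,H(\rho)^3 .
\end{align*}
In the last step we used $\alpha>\frac13$ to integrate $\lambda_s^3$, and also $\e H(\rho)=(\rho/N)^\alpha\le1$. Divide by $H(r)^2$. The first term is then at most $(\rho/N)^{1-2\alpha}$. The second is at most $(\rho/N)^\alpha(1\vee\frac r\rho)^{1-2\alpha}\le(\rho/N)^{3\alpha-1}$. Since $\rho/N\lesssim N^{-\theta/2}$, we obtain
\begin{equation}\label{eq:cheb}
\Pro\big(|Y_{s_1}-Y_{s_0}|>B\,\big|\,\sigma(s_0)\big)\le\tfrac1{10},\qquad B:=N^{-2c_0\theta}H(r).
\end{equation}

We upgrade this by the usual stopping time iteration. Let $\vartheta_*$ be the first time that $\sigma$ is not $(R+1)$-good. Set $\vartheta_0:=s_0$, and let $\vartheta_{i+1}$ be the first time after $\vartheta_i$ at which $|Y-Y_{\vartheta_i}|>2B$. Apply \eqref{eq:cheb} from both $\vartheta_i$ and $\vartheta_{i+1}$. On $\{\vartheta_i<\vartheta_*\wedge s_1\}$, this shows that $\{\vartheta_{i+1}<\vartheta_*\wedge s_1\}$ has conditional probability at most $\frac19$. The jumps of $Y$ are at most $2\le B$. So w.o.p.\ $Y$ varies by $O(B\log^2N)$ on $[s_0,s_1]\cap[0,\vartheta_*]$.

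Cover $[0,t]$ by $O(N^\kappa)$ such intervals, and take a union bound over $I$ and $t$. Given $s\le\vartheta_*\wedge N^{\beta+\kappa}$, choose $t=\lceil s\rceil$. Then
\[
\Big|\sum_{i\in I}\big(\sigma(s)-p_s*\sigma(0)\big)_i\Big|\le|Y_s-Y_0|+O(1)\le N^{-c_0\theta}H(r).
\]
The heat flow preserves $R$-goodness, so this also shows that $\vartheta_*>N^{\beta+\kappa}$.
\end{proof}

\begin{proposition}\label{prop:corr}
The statement $(C_{2-\theta})$ holds.
\end{proposition}

\begin{proof}
Fix $\kappa<\min\{c_0\theta,\alpha\theta/m_0\}$ such that $(2-\theta)/\kappa$ is an integer. The statement $(C_0)$ is trivial, since $\lambda_t=1$ for $t\le1$. Assume $(C_\beta)$, and let $N^\beta\le t\le N^{\beta+\kappa}\le N^{2-\theta}$. Write $\lambda:=\lambda_t$.

By Lemma~\ref{lem:good}, w.o.p.\ $\sigma$ is $(R+1)$-good throughout $[0,t]$. For $s\in[t/2,t]$, apply $(C_\beta)$ from time $s-N^\beta/2$. Since $\lambda_{N^\beta/2}\le N^{\kappa/2}\lambda$, this gives the crude bound
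\begin{equation}\label{eq:crude}
\|v_s\|_{\lambda,n}\prec N^{\kappa n/2}\qquad\text{for all }n .
\end{equation}
To improve it, fix an integer $L$, set $t':=t/(2L)$, and write
\[
v_s=P_{t'}v_{s-t'}+\int_0^{t'}K_{s'}v_{s-s'}\,\frac{ds'}{s'+\sqrt{s'}} .
\]
Conditioning on $\sigma(s-t')$ and using Lemma~\ref{lem:ssep}, we see that the first term is $\prec\lambda^{|S|}\le W_\lambda(S)$. For the second term we use Proposition~\ref{prop:K} and the bound $\e\lambda\sqrt{1+t}+\e/\lambda\lesssim N^{-\alpha\theta/2}$. Thus
\[
\|v_s\|_{\lambda,n}\prec1+N^{-\alpha\theta/2}\sup_{s'\in[s-t',s]}\|v_{s'}\|_{\lambda,n+m_0}.
\]
Iterate this $L$ times from $s=t$, and then apply \eqref{eq:crude}. We obtain
\[
\|v_t\|_{\lambda,n}\prec1+N^{-L\alpha\theta/2+\kappa(n+Lm_0)/2}.
\]
Since $\kappa m_0<\alpha\theta$, the right side is bounded for large $L$. This proves $(C_{\beta+\kappa})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
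The first bound is Lemma~\ref{lem:good} with $\beta+\kappa=2-\theta$. For the second, let $I$ be an arc of length $r$ in one lane and let $t=2\tau N^2$. Expand the power below using $\sigma_i^2=1$, and apply Proposition~\ref{prop:corr} and \eqref{eq:mass}. This gives
\[
\Ex\Big(\sum_{i\in I}\sigma_i(t)\Big)^{2n}\prec(r\lambda_t+\sqrt r)^{2n}\lesssim(r/\tau)^n ,
\]
because $\lambda_t\le\e\tau^{-1/2}$. Markov's inequality and a union bound over $I$ complete the proof.
\end{proof}

\section{Comparison of Perturbation Series: Proof of Proposition~\ref{prop:step}}\label{sect:comp}

In this section the exponents $c,C,\gamma>0$ may depend on degrees and on orders of expansion, but \emph{never on $\theta$}. Norms of correlation functions are taken over degrees up to a fixed bound, which may be larger on the right side of an inequality. We write $\|v\|$ for $\|v\|_{\e,n}$ and set $|v|_\infty:=\sup_S\e^{-|S|}|v(S)|$, so that $\|v\|\le|v|_\infty$. We let $|v|_\Lip$ be $|v|_\infty$ plus the Lipschitz constant of $\e^{-|S|}v(S)$ as a function of the positions $S/N$, the lanes being fixed.

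For a smooth symmetric function $g$ on $(\{1,\dots,d\}\times\T)^n$, let $\|g\|$ be its $C^k$ norm, with $k$ large in terms of $n$. Let $g_t:=e^{t\Delta/N^2}g$, and define
\[
\langle g,v\rangle:=\e^n\sum_{|S|=n}g(S/N)v(S),\qquad
\cQ(g,v):=-n\e^{n-1}\sum_{e,U}\partial_1g\big((e,U)/N\big)\,v[J_{e,U}].
\]
We have
\begin{equation}\label{eq:total}
\e^n\sum_SW_\e(S)\lesssim1,\qquad\e^{n-1}\sum_{e,U}W^J_\e(e,U)\prec1 .
\end{equation}
The first bound is \eqref{eq:mass}. The second is Lemma~\ref{lem:weight} with $\rho=N$ and with the points of $S$ at mutual distances of order $N$.

\begin{lemma}\label{lem:contact}
For $t\le N^2$, each of the differences
\[
\langle g,P_tv\rangle-\langle g_t,v\rangle,\qquad\langle g,K_tv\rangle-\frac{t+\sqrt t}{N^2}\,\cQ(g_t,v)
\]
vanishes in the Gaussian model and is $\prec N^{-1}\|g\|\|v\|$ in the particle model.
\end{lemma}

\begin{proof}
The Gaussian case is \eqref{eq:sbp}. For particles, $\cS$ acts on $g(\cdot/N)$ as the lattice Laplacian, except when two points are adjacent in one lane. The correction there is a multiple of $g(x,x)+g(y,y)-2g(x,y)$ with $|x-y|=1/N$. By the symmetry of $g$ this is $O(N^{-2}\|g\|)$.

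Restricting the first sum in \eqref{eq:total} to tuples with two adjacent points gains a factor $\prec N^{-1}$. This is clear if both points are roots. Otherwise one pair has only one free point, and it contributes $\log N$ in place of $N$. Hence, for any $w$,
\[
\langle g,\cS w\rangle-N^{-2}\langle\Delta g,w\rangle\prec N^{-3}\|g\|\|w\| .
\]
Now integrate $\partial_s\langle g_{t-s},P_sw\rangle$ over $[0,t]$. For $w=v$ this gives the first claim. For $w=\e Av$ we have $\|P_sw\|\prec\|v\|/(s+\sqrt s)$, and so
\[
\langle g,K_tv\rangle-(t+\sqrt t)\,\e\langle g_t,Av\rangle\prec N^{-1}\|g\|\|v\|.
\]
The second claim follows from \eqref{eq:sbp}, Taylor's formula and \eqref{eq:total}.
\end{proof}

Let $N^{-1/2}\le\eta\le\tau^{1/2}$, and call $t$ \emph{long} if $\eta^2N^2\le t\le N^2$. Note that $K_t$ is a bounded multiple of $P_{t/2}K_{t/2}$. So Lemma~\ref{lem:kernel}, Proposition~\ref{prop:K} and \eqref{eq:total} give
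\begin{equation}\label{eq:smooth}
|P_tv|_\Lip+|K_tv|_\Lip\le\eta^{-C}\|v\|\qquad\text{for long }t .
\end{equation}
Let $v,v'$ be correlation functions of either model with $|v|_\Lip,|v'|_\Lip\le D$. Then
\begin{equation}\label{eq:interp}
|\langle g,v\rangle-\langle g,v'\rangle|\le D\delta\|g\|\ \text{ for all }g\quad\Longrightarrow\quad|v-v'|_\infty\lesssim D(\delta+N^{-1})^\gamma ,
\end{equation}
where $v-v'$ is evaluated on the tuples for which both are defined. To see this, extend both to Lipschitz functions on the continuum, and test against a symmetrized bump function of width $(\delta+N^{-1})^\gamma$.

The next lemma says that the two models agree when all the times are long.

\begin{lemma}\label{lem:long}
Let $v$ and $\bar v$ be correlation functions of the particle model and of the Gaussian model, with $|v|_\Lip,|\bar v|_\Lip\le D$ and $|v-\bar v|_\infty\le D\delta$. Then for long $t$,
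\[
|K_tv-K_t\bar v|_\infty\le\eta^{-C}D(\delta+N^{-1})^\gamma.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contact}, \eqref{eq:smooth} and \eqref{eq:interp}, it suffices to show that $\cQ(g,v)-\cQ(g,\bar v)\lesssim\delta+N^{-1}$ when $D=\|g\|=1$. Write \eqref{eq:J} as
\[
J_{e,U}=(j_e-\bar\jmath_a)\sigma_U-\ind_{\{e\cap U\ne\emptyset\}}\,j_e\sigma_U .
\]

Consider a monomial $\sigma_V$ of $j_e-\bar\jmath_a$. There are $O(N^{n-i})$ tuples $(e,U)$ with $|V\cap U|=i$, and for these $\sigma_V\sigma_U$ has degree $n-1+|V|-2i$. They contribute $O(\e^{|V|-2})$ to $\cQ$. So up to $O(N^{-1})$ only $|V|=2$ matters.

In that case $\sigma_V\sigma_U$ is obtained by deleting the $i\in\{0,1,2\}$ common points of $V$ and $U$. The product formula for Wick polynomials gives the same three terms for the Gaussian $J_{e,U}$, with $\varrho*\varrho$ in place of the Kronecker delta. Both kernels have mass one and bounded range. By \eqref{eq:Gamma}, if we move both points of each $V$ to the position of $e$, then the quadratic part of $j_e$ becomes the quadratic form $\Gamma^a$. By Lipschitz continuity, these terms are therefore Riemann sums for $\cQ(g,\bar v)$, with error $O(\delta+N^{-1})$.

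It remains to treat $e\cap U\ne\emptyset$. The same counting shows that the terms where $U$ contains exactly one endpoint of $e$ have total size $O(1)$. Since $j_e(\sigma_{e^-}+\sigma_{e^+})=0$, they cancel in pairs, up to the $O(N^{-1})$ variation of $\partial_1g$. If $U=(e^-,e^+,U_0)$, then $j_e\sigma_U=-j_e\sigma_{U_0}$, and only the constant $\bar\jmath_a$ contributes more than $O(N^{-1})$. It multiplies a Riemann sum for $\int\partial_1g(x,x,x,U_0/N)\,dx$, with all three points in lane $a$. By symmetry the integrand is a total derivative, so the integral is zero.
\end{proof}

We next show that short times do not contribute. This is where the reflection symmetry is used.

\begin{lemma}\label{lem:short}
Let $t$ be long, let $N^{-1/2}\le\zeta\le\eta$, and let $s_1,\dots,s_l\le\zeta^2N^2$ with $l\ge1$. In either model,
\[
|K_tK_{s_1}\cdots K_{s_l}v|_\infty\le\eta^{-C}\zeta^\gamma\,|v|_\Lip .
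\]
\end{lemma}

\begin{proof}
Normalize $|v|_\Lip=1$. By Lemma~\ref{lem:contact}, \eqref{eq:smooth} and \eqref{eq:interp}, it suffices to show that
\begin{equation}\label{eq:shortgoal}
\cQ(g,K_{s_1}\cdots K_{s_l}v)\prec\zeta\qquad\text{when }\|g\|=1 .
\end{equation}
Let $K_s^*:=(s+\sqrt s)\,\e Ae^{s\cS}$, acting on polynomials. The summand in \eqref{eq:shortgoal} involves $v[K^*_{s_l}\cdots K^*_{s_1}J_{e,U}]$.

\emph{Factorization.} Set $\rho:=\zeta N\log^3N$. Split the $n$ points $(e,U)$ into \emph{clusters} by joining any two at distance at most $\rho$. Call the cluster of $e$ \emph{marked}. Then $J_{e,U}$ is a product of one polynomial for each cluster.

Up to negligible errors, the $l$ operators move points by less than $\rho/3$. On products of polynomials whose supports are this far apart, $A$ obeys the Leibniz rule. Also $e^{s\cS}$ is multiplicative on such products up to a negligible error, since the corresponding stirring particles or Brownian motions do not meet. So $K^*_{s_l}\cdots K^*_{s_1}J_{e,U}$ is a sum over the assignments of $1,\dots,l$ to clusters. Each term is a product over clusters, in which a cluster receives $K^*_{s_i}$ if $i$ is assigned to it, and $e^{s_i\cS}$ otherwise. We split each factor according to its degree.

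We say that a factor has \emph{type} $(k,p,q)$ if it has degree $q$, its cluster has $p$ points, and $k$ indices are assigned to the cluster. For the marked cluster we add one to $k$, to account for $J$. By \eqref{eq:pq}, $k+p+q$ is even.

\emph{Power counting.} Define the mass of a polynomial $\sum_Sf(S)\sigma_S$ to be $\sum_S\e^{|S|}|f(S)|$. The value of $v$ on a product of factors is bounded by the product of their masses. We claim that, for factors of type $(k,p,q)$,
\begin{equation}\label{eq:count}
\e^p\sum\text{mass}\prec\zeta^{\frac{k+p+q}2-1}\ \text{ (unmarked)},\qquad
\e^{p-1}\sum\text{mass}\prec\zeta^{\frac{k+p+q}2-2}\ \text{ (marked)},
\end{equation}
where the sums are over all positions of the points of the cluster.

To see this, take $\lambda:=\e\zeta^{-1/2}$. By Proposition~\ref{prop:K}, each $K_{s_i}$ has norm $\prec\zeta^{1/2}$ for the weight $W_\lambda$. A correlation function of degree $q$ that is bounded by one is at most $\lambda^{-q}W_\lambda$. By duality, an unmarked cluster $S$ has mass $\prec(\e/\lambda)^q\zeta^{k/2}W_\lambda(S)$. A marked cluster $(e,U_1)$ has mass $\prec(\e/\lambda)^q\zeta^{(k-1)/2}W^J_\lambda(e,U_1)$.

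Cover the positions of the cluster by $O(N/\rho)$ boxes of side $O(\rho)$. Center each box at a tuple with mutual distances of order $\rho$. Such a tuple has weight $\lesssim\lambda^p$, because $1/\rho\le\lambda^2$. By Lemma~\ref{lem:weight}, the sums of $W_\lambda$ and $W^J_\lambda$ are $\prec N\rho^{p-1}\lambda^p$ and $\prec N\rho^{p-1}\lambda^{p+1}$, respectively. This gives \eqref{eq:count}.

Factors of type $(1,1,0)$ vanish, since neither $A\sigma_i$ nor $J_{e,\emptyset}$ has a constant term. Type $(0,2,0)$ does not occur. All remaining exponents in \eqref{eq:count} are thus nonnegative integers. Up to an error $\prec\zeta$, we may assume that all unmarked factors have type $(0,1,1)$ and that the marked factor has $k+p+q=4$. In this case $k=l+1\ge2$, which leaves three types.

\emph{Cancellations.} In each of the three cases the absolute sum is $\prec1$, and we must gain a factor $\rho/N$. Fix the unmarked points. The marked factor is covariant under translations of its cluster.

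For type $(3,1,0)$, the marked factor is a constant that depends only on the lane of $e$. We have $\int\partial_1g\,dx_1=0$, and only $O(\rho)$ positions of $e$ are excluded. So the sum of $\partial_1g$ over $e$ is $O(\rho)$ in place of $O(N)$.

For the other two types, consider the reflection of all positions about $e$, with no change of sign. It fixes $J_{e,\emptyset}$, maps $J_{e,y}$ to $J_{e,\check y}$ where $\check y$ is the image of $y$, commutes with $\cS$, and anticommutes with $A$. For particles this follows from \eqref{eq:sym}.

For type $(2,1,1)$, the marked factor is $\sum_y\psi(y-e)\sigma_y$. It involves one application of $A$, so $\psi$ is odd and sums to zero in each lane. The Lipschitz continuity of $v$ then gains $\rho/N$.

For type $(2,2,0)$, the factor of the cluster $(e,y)$ is a constant $\psi(y-e)$, with $\psi$ again odd. If $e$ is farther than $2\rho$ from the unmarked points, the range of $y$ is symmetric about $e$, and the Lipschitz continuity of $\partial_1g$ gains $\rho/N$. The other positions of $e$ form a fraction $O(\rho/N)$. This proves \eqref{eq:shortgoal}.
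\end{proof}

It remains to match the initial conditions. For $f\in\cC^\alpha$ let
\[
G_g(f):=\e^n\int g(S/N)\,{:}\prod_{i\in S}u(i){:}\,dS,\qquad u:=\e(\partial_xf)(\cdot/N),
\]
be the Wick polynomial with kernel $g$. For a configuration $\sigma$,
\begin{equation}\label{eq:wick}
G_g(h_\sigma)=\e^n\sum_{S\text{ distinct}}g(S/N)\prod_{i\in S}\sigma_i+O\big(\e\|g\|(1+\|h_\sigma\|_\infty)^n\big).
\end{equation}
Indeed, by Fourier expansion we may take $g$ to be the symmetrization of $\phi_1\otimes\dots\otimes\phi_n$. Remove the constraint of distinctness by inclusion-exclusion over partitions of $\{1,\dots,n\}$. A singleton $\{i\}$ gives $\int\phi_i\cdot\partial_xh_\sigma+O(\e)$. A pair $\{i,i'\}$ gives $-\int\phi_i\cdot\phi_{i'}+O(\e^2)$. A larger block gives $O(\e)$. Up to the stated error, this is the formula for the Wick product.

\begin{lemma}\label{lem:init}
Let $\|h_0^N\|_\alpha\le R$, and let $v:=v_{\tau N^2}$. Let $\bar v_t(S):=\Ex\sigma_S$ in the Gaussian model, evaluated at $\Phi^0_{0,t/N^2}h^N_\tau$. Then for long $t$,
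\[
|P_tv|_\Lip+|\bar v_t|_\Lip\le\eta^{-C},\qquad|P_tv-\bar v_t|_\infty\le\eta^{-C}N^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Proposition~\ref{prop:corr} gives $\|v\|\le\tau^{-C}\le\eta^{-C'}$, so \eqref{eq:smooth} bounds $P_tv$. By Proposition~\ref{prop:reg}, $\|h^N_\tau\|_\infty$ has bounded moments. Given $h^N_\tau$, the field $u(t)$ is Gaussian. Its Wick moments are sums of products of the mean $e^{t\Delta}u(0)$ at single points and of $-e^{2t\Delta}\varrho*\varrho$ at pairs of points. These factors, and their derivatives in $S/N$, have size $\e\eta^{-C}\|h^N_\tau\|_\infty$ and $\e^2\eta^{-C}$. This bounds $\bar v_t$.

Finally, $\langle g,\bar v_t\rangle=\Ex G_{g_t}(h^N_\tau)$. By \eqref{eq:wick} and Lemma~\ref{lem:contact}, this is within $\e\eta^{-C}\|g\|$ of $\langle g,P_tv\rangle$. Now apply \eqref{eq:interp}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Write $X:=h^N_{2\tau}$, $Y:=\Phi_{0,\tau}h^N_\tau$ and $h_*:=e^{2\tau\Delta}h^N_0$. We take $\theta$ small, and fix it at the very end.

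\emph{Step 1: reduction to polynomials.} For small $c>0$, let $E$ be the event that $M_N\le\tau^{-c}$ and $\|h^N_\tau\|_\alpha\le R+1$. It holds w.o.p. By the local central limit theorem, for $t\ge\tau$ the operators $p^N_t$ and $e^{t\Delta}$ differ by at most $N^{-\gamma}\tau^{-C}$ on piecewise linear functions in $\cC^\alpha$. So by Propositions~\ref{prop:local} and~\ref{prop:reg}, w.o.p.\ both $X-h_*$ and $Y-h_*$ have $\alpha$-norm at most $\tau^c$ and $\alpha'$-norm $O(\tau^{-1})$.

Choose $n_0>2/c$. We may then replace $\varphi$ by its Taylor polynomial of degree $n_0-1$ at $h_*$, with error $O(\Lambda\tau^2)$. With the same error we may replace $X-h_*$ and $Y-h_*$ by their Fej\'er means of order $\tau^{-C}$. The resulting polynomial is a combination of functions $G_g$ with $n<n_0$ and $\|g\|\le1$, whose coefficients have total size at most $\Lambda\tau^{-C}$. It therefore suffices to prove, for such $g$ and for a given exponent $\omega$ independent of $\theta$, that
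\begin{equation}\label{eq:goal}
\Ex G_g(X)-\Ex[G_g(Y)\ind_E]\lesssim\tau^\omega .
\end{equation}

\emph{Step 2: the particle series.} Let $m$ be a large integer. Set $\tau_*:=\tau^m$, $\bar t:=\tau N^2$, $t_*:=\tau_*N^2$, $v:=v_{\bar t}$ and $\lambda:=\lambda_{\bar t}$. By \eqref{eq:wick}, $\Ex G_g(X)=\langle g,v_{2\bar t}\rangle+O(\e)$.

By Proposition~\ref{prop:corr}, $\|v_t\|_{\lambda,n'}\prec1$ for $t\in[\bar t,2\bar t]$ and all $n'$. By Proposition~\ref{prop:K}, each $K_t$ with $t\le\bar t$ has norm $\prec\tau^{\alpha/2}$ for the weight $W_\lambda$. Iterating Duhamel's formula, we get
\[
v_{2\bar t}=\sum_{k<m}\ \int_{t_0+\dots+t_k=\bar t}K_{t_0}\cdots K_{t_{k-1}}P_{t_k}v\,\prod_{i<k}\frac{dt_i}{t_i+\sqrt{t_i}}
\]
up to an error $\prec\tau^{m\alpha/2}W_\lambda$.

The region $t_k<t_*$ contributes $\prec(t_*/\bar t)W_\lambda$. Indeed, in this region some $t_i$ with $i<k$ exceeds $\bar t/(2k)$, and we may integrate over $t_k$ in place of this $t_i$. Next, by Lemma~\ref{lem:contact}, replacing $v_{2\bar t}$ with $P_{t_*}v_{2\bar t}$ changes $\langle g,v_{2\bar t}\rangle$ by $\prec(\tau_*+N^{-1})\|v_{2\bar t}\|_{\e,n}$. Finally, $W_\lambda\le\tau^{-n_0}W_\e$ in degree $n<n_0$. Hence, for $m$ large and then $\theta$ small,
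\begin{equation}\label{eq:series}
\Ex G_g(X)=\sum_{k<m}\int_{\Sigma_k}\big\langle g,K_{t_0}\cdots K_{t_{k-1}}P_{t_k}v\big\rangle\prod_{i<k}\frac{dt_i}{t_i+\sqrt{t_i}}+O(\tau^\omega),
\end{equation}
where $\Sigma_k:=\{t_0+\dots+t_k=\bar t+t_*,\ t_0\ge t_*,\ t_k\ge t_*\}$.

\emph{Step 3: the Gaussian series.} Let
\[
Y(z):=\Phi^0_{\tau,\tau+\tau_*}\Phi^z_{\tau_*,\tau}\Phi^0_{0,\tau_*}h^N_\tau .
\]
We work on $E$. By \eqref{eq:local} and Cauchy's estimate, $\Phi_{\tau_*,\tau}$ has a bounded Lipschitz constant on the ball of radius $R+2$. Using \eqref{eq:local} on the two short intervals, we obtain $\|Y(1)-Y\|_\infty\lesssim\tau_*^c$. Moreover $z\mapsto G_g(Y(z))$ is holomorphic and bounded for $|z|\le\tau^{-c}$. Thus $G_g(Y)$ is the sum of the first $m$ Taylor coefficients of this function, up to $O(\tau^{cm})$. Here $c$ does not depend on $m$.

The Taylor coefficients of the solution solve a triangular system of linear equations with spatially smooth data. They are defined off $E$ as well, and their moments are bounded by powers of $N$. So we may remove $\ind_E$ at a negligible cost. By It\^o's formula, while the nonlinearity is switched on, the $k$-th coefficient of the correlation function satisfies $\partial_tv^{(k)}=\cS v^{(k)}+\e Av^{(k-1)}$. Therefore, for $m$ large, $\Ex[G_g(Y)\ind_E]$ is given by the right side of \eqref{eq:series} with the Gaussian operators $K_t$, and with $\bar v_{t_k}$ in place of $P_{t_k}v$. We now fix $m$.

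\emph{Step 4: comparison of the integrands.} The measures in \eqref{eq:series} have mass $\prec1$. It suffices to show that the two integrands differ by $O(\tau^{\omega+1})$ at each point of $\Sigma_k$.

Let $L$ be large, and set $\eta_0:=\tau_*^{1/2}$ and $\eta_{j+1}:=\eta_j^L$. By the pigeonhole principle there is $j<m$ such that no $t_i$ lies in $(\eta_{j+1}^2N^2,\eta_j^2N^2)$. Set $\eta:=\eta_j$ and $\zeta:=\eta_{j+1}$. Each $t_i$ is then either long or at most $\zeta^2N^2$, and both $t_0$ and $t_k$ are long.

If all the $t_i$ are long, we apply Lemma~\ref{lem:init} and then Lemma~\ref{lem:long} $k$ times. The integrands differ by at most $\eta^{-C}N^{-\gamma}$.

Otherwise, choose a maximal run of consecutive times that are not long. It has a long time on each side. By Proposition~\ref{prop:K}, \eqref{eq:smooth} and Lemma~\ref{lem:init}, the correlation function on which the run acts has Lipschitz norm at most $\eta^{-C}$. Apply Lemma~\ref{lem:short} to the run and the long time on its left. The remaining operators have norm $\prec1$ for $\|\cdot\|$. By \eqref{eq:total}, each of the two integrands is at most $\eta^{-C}\zeta^\gamma=\eta^{L\gamma-C}$.

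In both cases $C$ and $\gamma$ do not depend on $L$ or $\theta$. Choose $L$ so that $L\gamma-C\ge2(\omega+1)$. Then choose $\theta$ so small that $\eta_m\ge N^{-1/2}$ and $\eta_m^{-C}N^{-\gamma}\le\tau^{\omega+1}$. This proves \eqref{eq:goal}.
\end{proof}

\section{The Lindeberg Replacement: Proof of Proposition~\ref{prop:tube}}\label{sect:lind}

We enlarge each $\cL_k$ by the functionals $(f^a(x)-f^a(y))/|x-y|^\alpha-R$, for all $a$ and all distinct $x,y\in N^{-1}\Z/\Z$. On piecewise linear functions their maximum is $\|f\|_\alpha-R$.

We smooth the constraints by a soft maximum, as in \cite{Cha}. Let $\chi$ be smooth and nonincreasing, equal to one on $(-\infty,\delta/2]$ and to zero on $[\delta,\infty)$. With $\beta:=\log^2N$, set
\[
\Psi_k(f):=\chi\Big(\frac1\beta\log\sum_{j=k}^{T/\tau}\sum_{l\in\cL_j}\exp\big(\beta\,l(\Phi_{k\tau,j\tau}f)\big)\Big),
\]
and $\Psi_k(f):=0$ if the flow explodes by time $T$. The argument of $\chi$ exceeds the maximum of the $l(\Phi_{k\tau,j\tau}f)$ by an amount between $0$ and $C/\log N$. Clearly
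\begin{equation}\label{eq:mono}
\Psi_k(f)\le\Psi_{k+1}(\Phi_{k\tau,(k+1)\tau}f).
\end{equation}

\begin{lemma}\label{lem:test}
Fix $M<\infty$. On $\{M_N\le M\}$, for all $k$, the derivatives of $\Psi_k$ up to order $n_0$ are $O(\beta^{n_0})$ on $\{\|f\|_\alpha<R+2\}$.
\end{lemma}

\begin{proof}
Suppose that $\Psi_k(f)\ne0$. We first show by induction that the trajectory of $f$ has $\alpha$-norm at most $R+2$ at all times $j\tau$. If this holds at time $j\tau$, then by \eqref{eq:local} the $\alpha'$-norm at time $(j+1)\tau$ is $O(\tau^{-(\alpha'-\alpha)/2})$. The solution at that time is therefore within $O((N\sqrt\tau)^{\alpha-\alpha'})=o(1)$ of its piecewise linear interpolation, in $\alpha$-norm. Since $\Psi_k(f)\ne0$, that interpolation has norm at most $R+\delta$. This completes the induction.

Now split $[k\tau,T]$ into boundedly many intervals, each so short in terms of $M$ and $R$ that Proposition~\ref{prop:local} applies on the complex ball of radius $R+4$. By Cauchy's estimates, all the maps $\Phi_{k\tau,j\tau}$ have bounded derivatives on a ball of fixed radius around $f$. The $i$-th derivative of the soft maximum, as a function on $\ell^\infty$, is $O(\beta^{i-1})$. This proves the bound near the closure of $\{\Psi_k\neq0\}$. Elsewhere $\Psi_k$ vanishes.
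\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tube}]
Let $\mathcal G_k$ be generated by the noise after time $k\tau$, and let
\[
E_k:=\{\Pro(M_N\le M\mid\mathcal G_k)>0\}.
\]
Up to null sets, $\{M_N\le M\}\subset E_k\subset E_{k+1}$. Since $\Psi_k$ is $\mathcal G_k$-measurable, the bound of Lemma~\ref{lem:test} holds almost surely on $E_k$. It therefore also holds for the deterministic function $\varphi_k(f):=\Ex[\Psi_k(f)\ind_{E_k}]$. By \eqref{eq:mono} and the independence of the noise on disjoint intervals,
\begin{equation}\label{eq:sub}
\varphi_k(f)\le\Ex\varphi_{k+1}(\Phi_{0,\tau}f).
\end{equation}
Note that $\varphi_k(f)=0$ if $l(f)\ge\delta$ for some $l\in\cL_k$.

Let $B_k$ be the event that $l(p^N_\tau h^N_{(j-1)\tau})\le2\delta$ for all $1\le j\le k$ and all $l\in\cL_j$. It is determined by the particle system up to time $(k-1)\tau$. Apply Proposition~\ref{prop:reg} successively at the times $0,\tau,\dots,k\tau$. Outside an event of negligible probability, this gives the following two facts.
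\begin{itemize}
\item On $B_k$, the path $h^N$ is $3\delta$-admissible up to time $k\tau$.
\item On $B_k\setminus B_{k+1}$, we have $\varphi_{k+1}(h^N_{(k+1)\tau})=0$.
\end{itemize}
Set $\pi_k:=\Ex[\ind_{B_k}\varphi_k(h^N_{k\tau})]$. For $k\ge1$, condition on the process up to time $(k-1)\tau$, and apply Proposition~\ref{prop:step} with $R+1$ in place of $R$. Together with \eqref{eq:sub}, this gives
\begin{align*}
\pi_{k+1}&\ge\Ex\big[\ind_{B_k}\varphi_{k+1}(h^N_{(k+1)\tau})\big]-\tau^2\\
&\ge\Ex\big[\ind_{B_k}\varphi_{k+1}(\Phi_{0,\tau}h^N_{k\tau})\big]-C\beta^{n_0}\tau^2\ \ge\ \pi_k-C\beta^{n_0}\tau^2 .
\end{align*}
Sum over $k<T/\tau$, and use the second fact above with $k=0$. We obtain
\[
\Pro(h^N\text{ is $3\delta$-admissible})\ge\pi_{T/\tau}-o(1)\ge\Ex\Psi_1(h^N_\tau)-\Pro(M_N>M)-o(1).
\]

By Proposition~\ref{prop:reg}, $h^N_\tau\to h_0$ in $\cC^\alpha$, in probability. Shift the noise by $\tau$, and use the last part of Proposition~\ref{prop:local} and the continuity of $t\mapsto h_t$ in $\cC^\alpha$. This gives
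\[
\Ex\Psi_1(h^N_\tau)\ge\Pro(T<T_*,\ h\text{ is $0$-admissible})-o(1).
\]
Since $\sup_N\Pro(M_N>M)\to0$ as $M\to\infty$, the proposition follows.
\end{proof}

\end{document}
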